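\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Cen}{\mathsf{Z}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\title[Differential operators on the nilpotent cone]{Differential operators on the nilpotent cone are not finitely generated}
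\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The algebra of differential operators on a smooth affine variety is finitely generated and Noetherian. Levasseur and Stafford showed that good behavior persists for the closure of the minimal nilpotent orbit in $\mathfrak{sl}_n$. We prove that for the full nilpotent cone of $\mathfrak{sl}_n$, $n\geqslant 6$, this algebra is not finitely generated and is neither left nor right Noetherian. The proof takes place on a four-dimensional transversal slice, where we find a bound on the operators that is sharp but never attained. The bound also shows that the algebra is not simple for any classical simple Lie algebra of rank at least $8$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The finiteness problem}
Let $X$ be an irreducible affine variety over $\C$ and let $D(X)$ be its algebra of differential operators in the sense of Grothendieck. For smooth $X$ this algebra is finitely generated, Noetherian and simple. Bernstein, Gelfand and Gelfand, \cite{BGG}, discovered that all three properties fail for the cone over a plane cubic. It has since been a basic problem to decide which singular varieties keep these properties, especially among those that arise in representation theory; see the introductions to \cite{LS1,SV}.

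A central example is the nilpotent cone $\Nil$ of a simple Lie algebra. It is a normal complete intersection, \cite{Kostant}, with rational singularities. The complement of the regular orbit has codimension $2$, so $D(\Nil)$ is also the algebra of global differential operators on a homogeneous space. For $\mathfrak{sl}_2$ we have $\Nil=\C^2/\{\pm1\}$, and $D(\Nil)$ has all three properties. As far as we know, it has remained open whether $D(\Nil)$ is always finitely generated or Noetherian. Our main result answers both questions in the negative.

\begin{Thm}\label{Thm:main}
Let $X$ be the nilpotent cone of $\mathfrak{sl}_n$, where $n\geqslant 6$. Then $D(X)$ is not finitely generated, and it is neither left nor right Noetherian.

The same holds if $X$ is the closure of a nilpotent conjugacy class of matrices whose Jordan type $\lambda=(\lambda_1\geqslant\lambda_2\geqslant\ldots)$, extended by zeros, satisfies $\lambda_i-\lambda_{i+1}\geqslant 6$ for some $i$.
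\end{Thm}

\subsection{Related work}
The closest earlier results concern small orbits, and they are positive. Astashkevich and Brylinski, \cite{AB}, constructed operators of degree $-1$ on the minimal orbits of the classical Lie algebras. Levasseur and Stafford, \cite{LS2}, described all differential operators on the minimal orbit of $\mathfrak{sl}_n$ and on some related varieties. Fu and Liu, \cite{FL}, recently proved that the affine closure of the cotangent bundle of that orbit is a symplectic variety.

On the negative side, Vigu\'e, \cite{Vigue}, extended the example of \cite{BGG} to other two-dimensional cones. Levasseur and Stafford, \cite{LS1}, used a quotient of the cubic cone to produce a badly behaved rational singularity, which is not Gorenstein. Mallory, \cite{Mallory}, answering a question of Hsiao, \cite{Hsiao}, showed that the cone over a smooth cubic surface has no operators of negative degree. This excludes simplicity, but it does not decide the finiteness properties.

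Our proof uses the slice to the orbit $(n-2,2)$ in $\mathfrak{sl}_n$. Bellamy, Bonnaf\'e, Fu, Juteau, Levy and Sommers, \cite{BBFJLS}, identified the singularity of its $n$-fold cover with that of a blow-up of a dihedral quotient of $\C^4$, and studied the resulting action of $\GL_2$. The coordinates in Section \ref{SS_charts} are a version of their description. The models of slices by matrix polynomials follow Mirkovi\'c and Vybornov, \cite{MV}. The idea of contradicting finite generation by a bound that is approached but not reached goes back to Zariski, \cite{Zariski}.

\subsection{Further results and the method}
Write $Y_n$ for the slice just mentioned. It is a four-dimensional cone, and we show that the failure of finiteness passes from $D(Y_n)$ to $D(\Nil)$.

A dense open subset of $Y_n$ is a finite quotient of $\GL_2$. So any $P\in D(Y_n)$ is a combination of left-invariant operators with coefficients in $\C[\GL_2]$. Let $k(P)$ be the largest order of pole of these coefficients along $\det=0$.

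\begin{Thm}\label{Thm:slope}
Let $n\geqslant 6$. As $P$ runs over the homogeneous elements of $D(Y_n)$ with $k(P)>0$, the infimum of $\deg P/k(P)$ equals $(n-6)/3$. It is not attained.
\end{Thm}

Regularity of $P$ on $Y_n$ forces its leading coefficient to vanish to order $k(P)/3$ along $n$ planes in the quadric $\det=0$. Counting zeros gives the lower bound. In the case of equality the next coefficient violates the residue theorem; this is a form of the Fuchs relation for ordinary differential equations. A rank count among the right-invariant operators on $\GL_2$ shows that the bound is sharp.

The lower bound alone can be carried over to the other classical types, and gives the following.

\begin{Thm}\label{Thm:simple}
Let $X$ be as in Theorem \ref{Thm:main}, or the nilpotent cone of type $B_n$ with $n\geqslant6$, $C_n$ with $n\geqslant 7$, or $D_n$ with $n\geqslant 8$. Then the $D(X)$-module $\C[X]$ has infinite length, and $D(X)$ is not simple.
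\end{Thm}

The situation in positive characteristic is different. There the variety of nilpotent matrices is $F$-regular, see \cite{JPS}, so its coordinate ring is a simple module over the differential operators by \cite{Smith}.

We do not decide the finiteness properties of $D(\Nil)$ outside type $A$, or for $\mathfrak{sl}_3,\mathfrak{sl}_4,\mathfrak{sl}_5$.

\subsection{Notation and conventions}
The base field is $\C$. By a {\it cone} we mean a normal irreducible affine variety $Y$ of positive dimension with a grading $\C[Y]=\bigoplus_{i\geqslant0}\C[Y]_i$ such that $\C[Y]_0=\C$. Its vertex is denoted by $0$. The algebra $D(Y)$ is then $\Z$-graded. The {\it degree} of an operator always refers to this grading and not to its order.

The following notation is used in several sections.
\begin{itemize}
\item $Y_n,Z_n,\widetilde Z_n$ are the four-dimensional cones of Section \ref{SS_slices}.
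\item $G:=\GL_2$, and $\delta$ is the determinant on $\Mat_2$.
\item $\U:=U(\gl_2)$, with center $\Cen$. A scalar in $\U$ is a multiple of the unit of $\U$, not of the identity matrix.
\item For a row $r=(a,b)$, the column $(b,-a)^t$ is denoted by $r^\perp$.
\item $[\theta]_b:=\theta(\theta-2)\cdots(\theta-2b+2)$.
\end{itemize}

\section{Preliminaries on differential operators and slices}
\subsection{Smooth equivalence}\label{SS_smooth}
We need some standard facts, see \cite[\S16.8]{EGA} and \cite[Chapter 15]{MR}.
\begin{itemize}
\item[(D1)] $D(X)$ consists of the differential operators on the field $\C(X)$ that preserve $\C[X]$, and its formation commutes with localization. An operator on $\C(X)$ is called {\it regular} at a scheme point if it preserves the local ring. If $X$ is normal, an operator that is regular in codimension $1$ belongs to $D(X)$.
\item[(D2)] An operator on $\C(X)$ extends uniquely to any finite field extension. If $W\to X$ is an \'etale morphism of irreducible affine varieties, then
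$$\C[W]\otimes_{\C[X]}D(X)=D(W)=D(X)\otimes_{\C[X]}\C[W].$$
More generally, $\C[W]\B=\B\,\C[W]$ for each $\C[X]$-subbimodule $\B\subset D(X)$. Indeed, $\B$ is a union of modules over infinitesimal neighborhoods of the diagonal, and these neighborhoods for $W$ arise from those for $X$ by base change along either projection.
\item[(D3)] $D(X\times\Af^a)=D(X)\otimes D(\Af^a)$. This is an iterated Ore extension of $D(X)$, so it inherits finite generation and either Noetherian property from $D(X)$.
\end{itemize}

Two pointed varieties are {\it smoothly equivalent} if a third pointed variety admits smooth morphisms to both.

\begin{Lem}\label{Lem:transfer}
Let $X$ be a normal irreducible affine variety, $x\in X$, and let $Y$ be a cone such that $(X,x)$ is smoothly equivalent to $(Y,0)$. Assume that $D(Y)_{<0}=0$.
\begin{enumerate}
\item The $D(X)$-module $\C[X]$ has infinite length, and $D(X)$ is not simple.
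\item Assume also that $D(Y)$ is the union of proper graded subalgebras $\B_1\subset\B_2\subset\ldots$ containing $D(Y)_0$. Then $D(X)$ is not finitely generated, and is neither left nor right Noetherian.
\end{enumerate}
\end{Lem}
\begin{proof}
There is an irreducible affine pointed variety $(W,w)$ with \'etale morphisms to $X':=X\times\Af^a$ and $Y':=Y\times\Af^b$ sending $w$ to $(x,0)$ and $(0,0)$. Let $\m\subset\C[Y]$ and $\m_w\subset\C[W]$ be the maximal ideals of $0$ and $w$.

{\it Step 1}. For $j>0$ the ideal $\C[Y]_{\geqslant j}$ is $D(Y)$-stable. By (D2) and (D3), the ideal $\C[Y]_{\geqslant j}\C[W]$ is $D(W)$-stable. So its intersection $I_j$ with $\C[X]$ is a proper $D(X)$-submodule.

The vertex of $Y$ is singular, since otherwise $Y$ is smooth and $\C[Y]$ is a simple $D(Y)$-module. Hence the fiber of $W$ over $0\in Y$ maps to the singular locus of $X$. So $I_j$ contains a power of every function vanishing on that locus, and $I_j\neq0$. By the Krull intersection theorem, $\bigcap_jI_j=0$. Thus $\C[X]$ has infinite length. The annihilator of $\C[X]/I_1$ is a proper nonzero ideal of $D(X)$. This proves (1).

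{\it Step 2}. After omitting finitely many $\B_i$ we may assume that $\C[Y]\subset\B_1$. By (D2), the spaces $\C[W](\B_i\otimes D(\Af^b))$ are subalgebras of $D(W)$, and their union is $D(W)$. By the graded Nakayama lemma, the nonzero left $\C[Y]$-module $D(Y)/\B_i$ has a nonzero fiber at $0$. So these subalgebras are proper, and $D(W)$ is not finitely generated. By (D2) and (D3), neither is $D(X)$.

{\it Step 3}. Let $J_i\subset D(Y)$ be the two-sided ideal generated by $(\B_i)_{>0}$. Then $\m\subset J_i$ and $\bigcup_iJ_i=D(Y)_{>0}$. If $J_i=D(Y)_{>0}$, induction on the degree gives $\B_i=D(Y)$. So the chain $(J_i)$ does not stabilize.

Consider the right $D(W)$-module $\Delta:=D(W)/\m_wD(W)$. By (D2), it is cyclic over $D(X')$. Over $D(Y')$ it is $(D(Y)/\m D(Y))\otimes\Delta'$, where $\Delta'$ is the analogous module for $0\in\Af^b$. The $D(Y')$-submodules $(J_i/\m D(Y))\otimes\Delta'$ form a chain that does not stabilize. Each element of $\Delta$ is killed by a power of $\m_w$, and $\C[Y']$ surjects onto $\C[W]/\m_w^j$ for all $j$. So these submodules are stable under $\C[W]$, hence under $D(W)\supset D(X')$. Therefore $D(X')$ and $D(X)$ are not right Noetherian. The same argument with $D(W)/D(W)\m_w$ works on the left.
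\end{proof}

\subsection{Slices and matrix polynomials}\label{SS_slices}
Let $\mu=(\mu_1,\ldots,\mu_r)$ be positive integers with sum $m$. Let $\T_\mu$ be the affine space of $r\times r$ matrices $T(z)$ over $\C[z]$ such that $T_{ii}$ is monic of degree $\mu_i$ and $\deg T_{ij}<\min(\mu_i,\mu_j)$ for $i\neq j$. We give the coefficient of $z^a$ in $T_{ij}$ the degree $\mu_i+\mu_j-2a$. The corresponding action of $\C^\times$ contracts $\T_\mu$ to $T_0:=\operatorname{diag}(z^{\mu_i})$.

If all $\mu_i$ have the same parity, put $\epsilon:=(-1)^{\mu_i}$ and let $\T^\epsilon_\mu\subset\T_\mu$ be given by $T(-z)^t=\epsilon T(z)$. Let $S_\mu\subset\T_\mu$ and $S^\epsilon_\mu\subset\T^\epsilon_\mu$ be the reduced subvarieties where $\det T(z)=z^m$.

\begin{Lem}\label{Lem:slices}
The varieties $S_\mu,S^+_\mu,S^-_\mu$ are cones. At $T_0$ they are smoothly equivalent to the nilpotent cones of $\mathfrak{sl}_m,\mathfrak{sp}_m,\mathfrak{so}_m$, respectively, at an element of Jordan type $\mu$.
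\end{Lem}
\begin{proof}
The module $N_T:=\C[z]^r/T\C[z]^r$ has the basis $z^ae_i$, $0\leqslant a<\mu_i$. Let $x_T\in\gl_m$ be the matrix of $z$ in this basis, and put $x_0:=x_{T_0}$. The characteristic polynomial of $x_T$ is $\det T$. We have
$$\gl_m/[\gl_m,x_0]=\operatorname{Ext}^1_{\C[z]}(N_{T_0},N_{T_0})=\bigoplus_{i,j}\C[z]/(z^{\min(\mu_i,\mu_j)}).$$
Up to sign, the class of the first order deformation given by a tangent vector $\dot T$ is the collection of its entries. So the tangent space of $\T_\mu$ at $T_0$ maps isomorphically onto this quotient. Hence $\GL_m\times\T_\mu\to\gl_m$ is smooth at $(1,T_0)$. Taking the preimage of the nilpotent cone gives the smooth equivalence for $S_\mu$.

For $T\in\T^\epsilon_\mu$, the formula $\operatorname{Res}_{z=\infty}p(-z)^tT(z)^{-1}q(z)\,dz$ defines a bilinear form on $N_T$ for which $z$ is skew. It is alternating for $\epsilon=1$, symmetric for $\epsilon=-1$, and nondegenerate near $T_0$. Let $\g$ be the Lie algebra of the form at $T_0$. On an \'etale neighborhood of $T_0$ we can make the form constant by a change of basis that is trivial at $T_0$. Then $x_T\in\g$. By the previous paragraph, the tangent space of $\T^\epsilon_\mu$ injects into $\g/[\g,x_0]$. Both have dimension $\sum_i\lfloor\mu_i/2\rfloor+\sum_{i<j}\min(\mu_i,\mu_j)$, see \cite[Section 6.1]{CM}. We conclude as before.

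Since nilpotent cones are normal, our varieties are normal at $T_0$. The contracting action makes them normal and connected.
\end{proof}

For $n\geqslant4$ we put $Y_n:=S_{(2,n-2)}$ and $Z_n:=S^+_{(4,2n-4)}$. Explicitly,
\begin{align*}
Y_n&=\{(A,A',B,C)\mid AA'-BC=z^n\},\\
Z_n&=\{(A,A',B)\mid AA'-B(z)B(-z)=z^{2n}\}.
\end{align*}
In both cases $A$ and $A'$ are monic, and $A'$ is determined by the other entries. For $Y_n$ we have $\deg A=2$ and $\deg B,\deg C\leqslant1$. For $Z_n$ the polynomials $A,A'$ are even, $\deg A=4$ and $\deg B\leqslant3$. Let $\widetilde Z_n\to Z_n$ be the double cover obtained by adjoining $\alpha,\beta$ with
$$\alpha^2=A(0),\qquad\alpha\beta=B(0),\qquad\beta^2=A'(0).$$

\begin{Lem}\label{Lem:BD}
We have graded isomorphisms $S^-_{(5,2n-5)}\cong Z_{n-1}$ for $n\geqslant5$ and $S^-_{(3,2n-3,1)}\cong\widetilde Z_{n+1}$ for $n\geqslant3$.
\end{Lem}
\begin{proof}
In the first case $T_{11}=zA$ and $T_{22}=zA'$, and the equation is $z^2AA'+T_{12}(z)T_{12}(-z)=z^{2n}$. It forces $T_{12}=zB$, and we divide by $z^2$. In the second case put $\alpha:=T_{13}$, $\beta:=T_{23}$ and
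$$A:=zT_{11}+\alpha^2,\qquad B:=zT_{12}+\alpha\beta,\qquad A':=zT_{22}+\beta^2.$$
Then $z\det T=AA'-B(z)B(-z)$, and $T$ can be recovered from these data.
\end{proof}

\section{Differential operators on $Y_n$}
Throughout this section $n\geqslant4$. In Section \ref{SS_charts} we realize $D(Y_n)$ inside $D(G)$. In Section \ref{SS_symbols} we turn this description into vanishing conditions on the coefficients of an operator.

\subsection{Coordinates}\label{SS_charts}
Write a matrix $M\in\Mat_2$ as
$$M=\begin{pmatrix}u_1&v_2\\u_2&v_1\end{pmatrix},$$
and let $r_1,r_2$ be its rows. Put $z_i:=u_iv_i$, so that $\delta=z_1-z_2$. Define $\pi:G\to Y_n$ by
$$A=(z-z_1)(z-z_2),\qquad B(z_i)=u_i^n,\qquad C(z_i)=-v_i^n.$$
This morphism is graded if the entries of $M$ have degree $1$.

Let $\Gamma$ be the finite group generated by the exchange of rows $\sigma$ and the maps
$$M\mapsto\operatorname{diag}(\zeta,1)\,M\operatorname{diag}(1,\zeta^{-1}),\qquad\zeta^n=1.$$
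The latter send $(u_1,v_1)$ to $(\zeta u_1,\zeta^{-1}v_1)$ and fix $(u_2,v_2)$. So $\Gamma=(\Z/n)\wr S_2$. Let $\partial Y_n\subset Y_n$ be the locus where $A$ has a double root. Off this locus, once the roots are ordered, the equations of $Y_n$ are $B(z_i)C(z_i)=-z_i^n$ for $i=1,2$. Each of them defines $\C^2/(\Z/n)$. Therefore $\pi$ identifies $G/\Gamma$ with $Y_n\setminus\partial Y_n$. The action of $\Gamma$ on $G$ is free in codimension $1$.

For each $\zeta$ with $\zeta^n=1$ we use the linear coordinates
$$\rho:=r_1-\zeta r_2,\qquad\rho':=r_1+\zeta r_2,$$
suppressing $\zeta$ in the notation. The matrix with rows $\rho/\delta,\rho'$ lies in the variety $H_\zeta$ of matrices with determinant $2\zeta$. Together with $\delta$, it gives an isomorphism $G\cong\C^\times\times H_\zeta$. Put
$$\R_\zeta:=\C[\delta^2]\otimes\C[H_\zeta]\subset\C[G].$$
The group $\Gamma$ permutes these $n$ algebras transitively. For $\zeta=1$, the involution $\sigma$ changes the sign of $\delta$ and fixes $H_1$.

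\begin{Lem}\label{Lem:chart}
The divisor $\partial Y_n$ is irreducible, and $\C[Y_n]\subset\R_1$. The morphism $\Spec\R_1\to Y_n$ is \'etale at the generic point of $\{\delta^2=0\}$ and sends it to the generic point of $\partial Y_n$.
\end{Lem}
\begin{proof}
Every component of $\partial Y_n$ has dimension $3$. Write $A=(z-s)^2$. For $s\neq0$, the polynomial $B$ is arbitrary with $B(s)\neq0$, and it determines $C$. This locus is irreducible. For $s=0$ the condition is $z^2\mid BC$, which defines a locus of dimension $2$. So $\partial Y_n$ is irreducible.

The algebra $\C[Y_n]$ is generated by
\begin{equation}\label{eq:coordinates}
\delta^2,\qquad z_1+z_2,\qquad u_1^n+u_2^n,\qquad(u_1^n-u_2^n)/\delta
\end{equation}
and the two analogous functions of $v_1,v_2$. They are $\sigma$-invariant and lie in $\R_1[\delta]$, because $u_1-u_2$ and $v_1-v_2$ are divisible by $\delta$ there. So they lie in $\R_1$.

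The functions (\ref{eq:coordinates}) are coordinates on the open subset of $Y_n$ where $A$ and $B$ are coprime. Write $\rho'=(2u,2v)$ and $y=(u_1-u_2)/\delta$. Then $u,v,y$ are algebraically independent on $H_1$. On $\{\delta^2=0\}$ the last three functions in (\ref{eq:coordinates}) become $2uv$, $2u^n$, $nu^{n-1}y$. These are algebraically independent as well, which proves the last claim.
\end{proof}

\begin{Cor}\label{Cor:description}
$D(Y_n)$ is the algebra of $\Gamma$-invariant operators in $D(G)$ that preserve $\R_1$. Such operators preserve every $\R_\zeta$.
\end{Cor}
\begin{proof}
Let $P\in D(Y_n)$. Since $\pi$ is \'etale in codimension $1$, (D1) and (D2) show that $P$ extends to an element of $D(G)^\Gamma$. It preserves $\C[G]^\sigma=\R_1[\delta^{-2}]$ and is regular along $\delta^2=0$ by Lemma \ref{Lem:chart}. So it preserves $\R_1$.

Conversely, suppose that $P\in D(G)^\Gamma$ preserves $\R_1$, and let $F\in\C[Y_n]$. Then $PF$ is a regular function on $Y_n\setminus\partial Y_n$. It lies in $\R_1$, so it has no pole along $\partial Y_n$. By normality, $PF\in\C[Y_n]$.
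\end{proof}

Fix $\zeta$, and let $\theta$ be the vector field whose flow rescales $\rho$ and fixes $\rho'$. On $\C^\times\times H_\zeta$ it is $\delta\partial_\delta$. Its centralizer is $D(G)^\theta=\C[\theta]\otimes D(H_\zeta)$.

\begin{Lem}\label{Lem:criterion}
An operator $P\in D(G)$ preserves $\R_\zeta$ if and only if $P=\sum_{j\in\Z}\delta^{2j}P_j$, where $P_j\in D(G)^\theta$ for all $j$, and $P_{-b}\in[\theta]_bD(G)^\theta$ for all $b>0$.
\end{Lem}
\begin{proof}
Write $P=\sum_i\delta^iQ_i(\theta)$, where each $Q_i$ is a polynomial with coefficients in $D(H_\zeta)$. For $\varphi\in\C[H_\zeta]$ we have $P(\delta^{2l}\varphi)=\sum_i\delta^{i+2l}Q_i(2l)\varphi$. So $P$ preserves $\R_\zeta$ exactly when $Q_i(2l)=0$ for all $l\geqslant0$ such that $i+2l$ is odd or negative.
\end{proof}

\subsection{Coefficients in the left-invariant frame}\label{SS_symbols}
We identify $\U$ with the algebra of left-invariant operators on $G$, so $\xi\in\gl_2$ has the flow $M\mapsto Me^{s\xi}$. Every $P\in D(G)$ can be written as $\sum_i\varphi_i\,p_i$ with $\varphi_i\in\C[G]$ and $p_i\in\U$. We record it by the $\U$-valued function
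$$P^\sharp(M):=\sum_i\varphi_i(M)\,p_i.$$
The operator $P$ is homogeneous of degree $d$ if and only if $P^\sharp$ is.

For $P\neq0$, let $k(P)$ be the least integer $k$ such that $\delta^kP^\sharp$ is a polynomial on $\Mat_2$. Put $k(0):=-\infty$. Since $\U$ preserves each space $\delta^{-k}\C[\Mat_2]$, we have
\begin{equation}\label{eq:k}
k(P+P')\leqslant\max(k(P),k(P')),\qquad k(PP')\leqslant k(P)+k(P').
\end{equation}

Fix $\zeta$ again, and put $\eta:=\frac1{2\zeta}(\rho')^\perp\rho$. This is a polynomial on $\Mat_2$ with values in $\gl_2$. We have $\rho\eta=\delta\rho$ and $\rho'\eta=0$. It follows that $\theta^\sharp=\eta/\delta$.

\begin{Lem}\label{Lem:vanishing}
Suppose that $P\in D(G)$ preserves $\R_\zeta$ and that $k:=k(P)>0$. Write $\delta^kP^\sharp=\sum_if_i$, where the polynomial $f_i$ in $\rho,\rho'$ is homogeneous of degree $i$ in $\rho$.
\begin{enumerate}
\item If $3i<k$, then $f_i=0$.
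\item If $k=3a$ with $a\in\Z$, then
$$f_a=\eta(\eta-2\delta)\cdots(\eta-2(a-1)\delta)\,c_\zeta(\rho')$$
for some $\U$-valued polynomial $c_\zeta$.
\end{enumerate}
\end{Lem}
\begin{proof}
The field $\theta$ is right-invariant, so it commutes with $\U$. Thus, for $Q\in D(G)^\theta$, the function $Q^\sharp$ has degree $0$ in $\rho$, and $(\theta Q)^\sharp=\theta^\sharp Q^\sharp$. The function $\delta$ has degree $1$ in $\rho$. In the notation of Lemma \ref{Lem:criterion} we get $f_{k+2j}=\delta^{k+2j}P_j^\sharp$, while $f_i=0$ if $k-i$ is odd.

Let $i=k-2b$ with $b>0$, and write $P_{-b}=[\theta]_bQ$. Then
$$f_i=\eta(\eta-2\delta)\cdots(\eta-2(b-1)\delta)\,c,\qquad c:=\delta^{i-b}Q^\sharp.$$
The algebra $(\C[\Mat_2]/(\delta))\otimes\U$ is a domain, and $\eta$ is nonzero in it. Since $f_i$ has no pole along $\delta=0$, neither does $c$. So $c$ is a polynomial, homogeneous in $\rho$ of degree $i-b=(3i-k)/2$. Both claims follow.
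\end{proof}

\section{Proof of Theorem \ref{Thm:slope}}
The theorem is the combination of Propositions \ref{Prop:bound} and \ref{Prop:sharp} below. Both proofs use the family of matrices
$$M(t,\tau,x):=\begin{pmatrix}tx+\tau&t\\x&1\end{pmatrix}.$$
Its rows are $tr+\tau r^\circ$ and $r$, where $r:=(x,1)$ and $r^\circ:=(1,0)$. Its determinant is $\tau$. We also put
$$\e:=r^\perp r=\begin{pmatrix}x&1\\-x^2&-x\end{pmatrix},\qquad\h:=r^\perp r^\circ=\begin{pmatrix}1&0\\-x&0\end{pmatrix}.$$
We view these as elements of $\gl_2[x]\subset\U[x]$, and their products are taken in $\U[x]$.

\subsection{The strict inequality}
\begin{Prop}\label{Prop:bound}
Let $n\geqslant4$, and let $P\in D(Y_n)$ be homogeneous of degree $d$ with $k:=k(P)>0$. Then $3d>(n-6)k$.
\end{Prop}
\begin{proof}
{\it Step 1}. The polynomial $f:=\delta^kP^\sharp$ is homogeneous of degree $\nu:=d+2k$. Write
$$F:=f(M(t,\tau,x))=F_0(t,x)+\tau F_1(t,x)+\ldots.$$
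The scalar multiples of the matrices $M(t,0,x)$ are dense in $\{\delta=0\}$. So $F_0\neq0$ by the minimality of $k$.

Let $\phi(x)\in\U[x]$ be the value of $f$ at the matrix with rows $r$ and $0$. The degree of $F$ in $(t,\tau)$ is at most $\nu$, and its component of degree $\nu$ is $t^\nu\phi(x+\tau/t)$. Therefore
\begin{equation}\label{eq:infinity}
F_0=t^\nu\phi+\ldots,\qquad F_1=t^{\nu-1}\frac{d\phi}{dx}+\ldots,
\end{equation}
where the dots stand for lower powers of $t$.

Let $\zeta^n=1$. On our family, $\rho=(t-\zeta)r+\tau r^\circ$ and $\rho'=2\zeta r+\rho$. Put $a:=\lceil k/3\rceil$. By Corollary \ref{Cor:description} and Lemma \ref{Lem:vanishing}(1), $F$ vanishes to order at least $a$ at $(t,\tau)=(\zeta,0)$. So
\begin{equation}\label{eq:divisible}
(t^n-1)^a\text{ divides }F_0,\qquad(t^n-1)^{a-1}\text{ divides }F_1.
\end{equation}
In particular $3\nu\geqslant3na\geqslant nk$, that is, $3d\geqslant(n-6)k$.

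{\it Step 2}. Assume that equality holds. Then $k=3a$, $\nu=na$, and $F_0=(t^n-1)^a\phi$ with $\phi\neq0$. The linear part of $\eta$ at $(\zeta,0)$ is $(t-\zeta)\e+\tau\h$. By Lemma \ref{Lem:vanishing}(2), the component of $F$ of degree $a$ in $(t-\zeta,\tau)$ is
$$\prod_{i=0}^{a-1}\bigl((t-\zeta)\e+\tau(\h-2i)\bigr)\cdot c_\zeta(2\zeta r).$$
Put $c:=(\zeta/n)^ac_\zeta(2\zeta r)\in\U[x]$. The coefficient of $(t-\zeta)^a$ gives $\phi=\e^ac$. As $\U[x]$ is a domain, $c$ does not depend on $\zeta$.

The coefficient of $(t-\zeta)^{a-1}\tau$ shows that the residue of $F_1\,dt/(t^n-1)^a$ at $\zeta$ is $\sum_{i=0}^{a-1}\e^i(\h-2i)\e^{a-1-i}c$. By (\ref{eq:infinity}), the sum of the $n$ residues is $d\phi/dx$. Thus
\begin{equation}\label{eq:Fuchs}
\frac d{dx}(\e^ac)=n\sum_{i=0}^{a-1}\e^i(\h-2i)\e^{a-1-i}\,c.
\end{equation}

{\it Step 3}. We show that (\ref{eq:Fuchs}) has no solution $c\neq0$. Let $\bar c\in S(\gl_2)[x]$ be the leading term of $c$ for the PBW filtration. In this commutative algebra, (\ref{eq:Fuchs}) gives
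$$\frac d{dx}(\e^a\bar c)=na\,\h\,\e^{a-1}\bar c.$$
The element $\e=E_{12}+x(E_{11}-E_{22})-x^2E_{21}$ is irreducible. Write $\e^a\bar c=\e^b\psi$ with $\psi$ not divisible by $\e$. Then
$$\Bigl(b\frac{d\e}{dx}-na\,\h\Bigr)\psi=-\e\frac{d\psi}{dx}.$$
So $\e$ divides $b\,d\e/dx-na\,\h$. Both are linear in $\gl_2$, so the quotient lies in $\C[x]$. This is impossible: $\e$ and $d\e/dx$ have trace $0$, while $\h$ has trace $1$ and $a>0$.
\end{proof}

\begin{Cor}\label{Cor:nonneg}
Let $n\geqslant6$. Then $D(Y_n)_{<0}=0$, and $k(P)\leqslant0$ for all $P\in D(Y_n)_0$.
\end{Cor}
\begin{proof}
Let $P\neq0$ be homogeneous. If $k(P)>0$, then $\deg P>0$ by Proposition \ref{Prop:bound}. Otherwise $P^\sharp$ is a polynomial, and $\deg P\geqslant0$.
\end{proof}

\subsection{Sharpness}
\begin{Prop}\label{Prop:sharp}
Let $n\geqslant6$ and $\kappa>(n-6)/3$. Then there is a homogeneous $P\in D(Y_n)$ with $k(P)>0$ and $\deg P<\kappa\,k(P)$.
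\end{Prop}
\begin{proof}
We look for $P=\delta^jv$, where $j>0$ is even and $v$ lies in the algebra $\V\cong U(\gl_2)$ of right-invariant operators on $G$. Such a $P$ has degree $2j$. The center of $\V$ is $\Cen$, the algebra of bi-invariant operators. Ranks are taken over $\Cen$, and the implied constants in $O(\cdot)$ depend only on $n$.

{\it Step 1}. Use the coordinates $\rho,\rho'$ and the field $\theta$ for $\zeta=1$. Put $E_-:=\sum_i\rho'_i\,\partial/\partial\rho_i$ and $E_+:=\sum_i\rho_i\,\partial/\partial\rho'_i$. Let $E^{(s)}$ be $E_-^s$ for $s\geqslant0$ and $E_+^{-s}$ for $s<0$.

Let $\V_m$ be the $\Cen$-span of the elements of $\V$ of order at most $m$. It is free over $\Cen$ with the basis $E^{(s)}\theta^i$, $|s|+i\leqslant m$. Indeed, $S(\gl_2)$ is free over its invariants, and the symbols of these monomials form a basis of functions on the nilpotent cone $\theta^2+E_+E_-=0$. So $v\in\V_m$ has a unique expression
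\begin{equation}\label{eq:expansion}
v=\sum_{s}E^{(s)}q_s(\theta),\qquad q_s\in\Cen[\theta],\quad\deg q_s\leqslant m-|s|.
\end{equation}
The involution $\sigma$ changes the signs of $E_\pm$ and fixes $\theta$. So for $v\in\V^\Gamma$ only even $s$ occur.

{\it Step 2}. Let $L_\xi\in\V$ be the field with flow $M\mapsto e^{s\xi}M$. Then
$$(L_{\xi_1}\cdots L_{\xi_m})^\sharp=(M^{-1}\xi_mM)\cdots(M^{-1}\xi_1M),$$
a product in $\U$. At $M(t,0,x)$ the polynomial $\delta M^{-1}\xi M$ takes the value
\begin{equation}\label{eq:leading}
\bigl(\xi_{12}+(\xi_{11}-\xi_{22})t-\xi_{21}t^2\bigr)\e.
\end{equation}
Hence, for $v\in\V_m$, the function $\delta^mv^\sharp$ is a polynomial. Its value at $M(t,0,x)$ is $\ell_m(v)\e^m$ for some $\ell_m(v)\in\Cen[t]$ of degree at most $2m$. The resulting map $\ell_m:\V_m/\V_{m-1}\to\Cen[t]_{\leqslant2m}$ is a surjection of free modules of rank $2m+1$, so it is an isomorphism. In particular,
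\begin{equation}\label{eq:k_exact}
k(\delta^jv)=m-j\quad\text{for }v\in\V_m\setminus\V_{m-1}.
\end{equation}

The group $\Gamma$ acts on the fields $L_\xi$ through conjugation of $\xi$ by the matrices $\operatorname{diag}(\zeta,1)$ and by the transposition matrix. Let $\mathcal G_m$ be the space of Laurent polynomials $g(w)$ whose exponents have absolute value at most $m/n$ and which satisfy $g(w^{-1})=(-1)^mg(w)$. By (\ref{eq:leading}), the map $\ell_m$ identifies $\V_m^\Gamma/\V_{m-1}^\Gamma$ with the $\Cen$-span of the polynomials $t^mg(t^n)$, $g\in\mathcal G_m$. Since $\dim\mathcal G_m=m/n+O(1)$, we obtain
\begin{equation}\label{eq:invariants}
\rk\V_m^\Gamma=\frac{m^2}{2n}+O(m).
\end{equation}

{\it Step 3}. Let $\mathsf S_j\subset\V^\Gamma$ be the $\Cen$-submodule of all $v$ such that, in (\ref{eq:expansion}), $[\theta]_{(s-j)/2}$ divides $q_s$ for every even $s>j$. We have
$$\delta^jv=\sum_s\delta^{j-s}\cdot(\delta^sE^{(s)})q_s(\theta),$$
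and $\delta^sE^{(s)}$ commutes with $\theta$. So Lemma \ref{Lem:criterion} and Corollary \ref{Cor:description} give $\delta^j\mathsf S_j\subset D(Y_n)$.

Let $m\geqslant j$. On $\V_m^\Gamma$, the condition on $q_s$ amounts to at most $\min((s-j)/2,m-s+1)$ linear equations over $\Cen$. The sum of these numbers over the even $s$ with $j<s\leqslant m$ is
$$\frac12\int_0^{m-j}\min(y/2,\,m-j-y)\,dy+O(m)=\frac{(m-j)^2}{12}+O(m).$$
With (\ref{eq:invariants}) this gives
\begin{equation}\label{eq:lower}
\rk(\mathsf S_j\cap\V_m)\geqslant\frac{m^2}{2n}-\frac{(m-j)^2}{12}+O(m).
\end{equation}

{\it Step 4}. We claim that (\ref{eq:lower}) is an equality when $m\geqslant j$ and $(n-6)m\leqslant nj$. Let $j<i\leqslant m$, and let $v\in\mathsf S_j$ lie in $\V_i\setminus\V_{i-1}$. By (\ref{eq:k_exact}) and by (\ref{eq:divisible}) for $\delta^jv$, the polynomial $\ell_i(v)$ vanishes at $t=1$ to order at least $(i-j)/3$.

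The order of a nonzero $g\in\mathcal G_i$ at $w=1$ has the parity of $i$ and is at most $2i/n$. Our assumption on $m$ gives $(i-j)/3\leqslant2i/n$. So the elements of $\mathcal G_i$ of order at least $(i-j)/3$ form a space of dimension at most $i/n-(i-j)/6+1$. This bounds the rank of $(\mathsf S_j\cap\V_i)/(\mathsf S_j\cap\V_{i-1})$. We sum over $j<i\leqslant m$ and use (\ref{eq:invariants}) to bound the rank of $\mathsf S_j\cap\V_j$. The claim follows.

{\it Step 5}. Put $y:=1+2/\kappa$. Then $(n-6)y<n$. Choose $y'>y$ with $(n-6)y'<n$. The function $\Phi(u):=u^2/(2n)-(u-1)^2/12$ has derivative $(n-(n-6)u)/(6n)$, so $\Phi(y')>\Phi(y)$. By Step 4,
$$\rk(\mathsf S_j\cap\V_{\lfloor y'j\rfloor})-\rk(\mathsf S_j\cap\V_{\lfloor yj\rfloor})=(\Phi(y')-\Phi(y))j^2+O(y'j).$$
This is positive for large even $j$. So some $v\in\mathsf S_j$ lies in $\V_m\setminus\V_{m-1}$ with $m>yj$. For $P:=\delta^jv$ we get $k(P)=m-j>2j/\kappa=\deg P/\kappa$.
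\end{proof}

\section{Nilpotent cones}
\subsection{The slices in types $B,C,D$}
\begin{Prop}\label{Prop:BCD}
Let $n\geqslant7$, and let $V$ be $Z_n$ or $\widetilde Z_n$. Then $D(V)_{<0}=0$.
\end{Prop}
\begin{proof}
By Lemmas \ref{Lem:slices} and \ref{Lem:BD}, $V$ is a cone. Put $N:=2n-2\geqslant12$ and $\delta':=z_1+z_2$. Let $\Omega\subset G$ be the open set where $\delta'\neq0$.

{\it Step 1}. Let $Y_N^\circ\subset Y_N$ be the open set where $A(z)$ and $A(-z)$ are coprime. It contains the generic point of $\partial Y_N$, and on it $z$ is invertible modulo $A$. Define $\varphi:Y_N^\circ\to Z_n$ by sending $(A,B,C)$ to the pair $(\hat A,\hat B)$ with
$$\hat A=A(z)A(-z),\qquad\hat B(z)\equiv zB,\quad\hat B(-z)\equiv zC\pmod A.$$
It identifies $Y_N^\circ$ with the variety of points of $Z_n$ together with a factorization of $\hat A$ as $A(z)A(-z)$ with coprime factors. So $\varphi$ is \'etale.

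Write $\hat B=B_0(z^2)+zB_1(z^2)$. The composition $\varphi\circ\pi$ extends to the morphism $\Omega\to Z_n$ given by $\hat A=(z^2-z_1^2)(z^2-z_2^2)$ and
$$B_0(z_i^2)=z_i(u_i^N-v_i^N)/2,\qquad B_1(z_i^2)=(u_i^N+v_i^N)/2.$$
For each $i$, these two functions and $z_i^2$ generate the invariants of the binary dihedral group $\mathbb D$ of order $2N$ in $\C[u_i,v_i]$. So this morphism identifies $\Omega/(\mathbb D\wr S_2)$ with an open subset of $Z_n$. It is graded, and it is \'etale in codimension $1$.

Setting $\alpha:=z_1z_2$ embeds $\C(\widetilde Z_n)$ into $\C(Y_N)$. By normality, both morphisms lift to the finite cover $\widetilde Z_n$. The lifts are \'etale in codimension $1$, because ramification indices multiply.

{\it Step 2}. The linear map $\iota:(u_2,v_2)\mapsto(v_2,-u_2)$ exchanges $\delta$ and $\delta'$. It fixes $\C[Z_n]$ and changes the sign of $\alpha$. So it induces a graded automorphism of $V$ of order at most $2$. If $D(V)_d\neq0$, we can therefore choose an eigenvector $P\in D(V)_d$ of $\iota$.

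By Step 1, $P$ extends to an operator on $\Omega$. Let $l\geqslant0$ be the least integer such that $(\delta\delta')^lP\in D(\Mat_2)$. If $l>0$, then the order of pole of $P$ along $\delta=0$ is exactly $l$, since $\iota$ exchanges the two divisors.

{\it Step 3}. The operator $P':=(\delta')^lP$ preserves $\C(Y_N)$ and is regular on $G$. Since $\varphi$ is \'etale, it is also regular at the generic point of $\partial Y_N$. Hence $P'\in D(Y_N)_{d+2l}$.

If $l=0$, then $d\geqslant0$ by Corollary \ref{Cor:nonneg}. Let $l>0$. The elements of $\U$ have polynomial coefficients, so $k(P')\geqslant l$. Proposition \ref{Prop:bound} gives
$$3(d+2l)>(N-6)k(P')\geqslant6l,$$
and so $d>0$.
\end{proof}

\subsection{Proofs of Theorems \ref{Thm:main} and \ref{Thm:simple}}
Let $X$ be as in Theorem \ref{Thm:main}. It is normal by \cite{KP1}. We first find a point at which $X$ is smoothly equivalent to $(Y_n,0)$ with $n\geqslant6$. For the nilpotent cone this is Lemma \ref{Lem:slices}.

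In general, put $n:=\lambda_i-\lambda_{i+1}$, and let $\mu$ be obtained from $\lambda$ by moving two boxes from row $i$ to row $i+1$. By a theorem of Kraft and Procesi, \cite[Proposition 3.1]{KP2}, erasing common initial rows and columns of $\lambda$ and $\mu$ does not change the smooth equivalence class of the closure of the orbit $\lambda$ at the orbit $\mu$. Erasing $i-1$ rows and $\lambda_{i+1}$ columns leaves the partitions $(n)$ and $(n-2,2)$, as required.

For $l\geqslant1$, let $\B_l\subset D(Y_n)$ be spanned by the homogeneous operators $P$ with
$$\deg P\geqslant\Bigl(\frac{n-6}3+\frac1l\Bigr)k(P).$$
By (\ref{eq:k}), $\B_l$ is a graded subalgebra, and all of its homogeneous elements satisfy this inequality. By Corollary \ref{Cor:nonneg}, we have $D(Y_n)_{<0}=0$, the $\B_l$ increase with $l$, and they contain $D(Y_n)_0$. Their union is $D(Y_n)$ by Proposition \ref{Prop:bound}. Each of them is proper by Proposition \ref{Prop:sharp}. Now Lemma \ref{Lem:transfer} gives Theorem \ref{Thm:main}, and also Theorem \ref{Thm:simple} for these $X$.

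Finally, by Lemmas \ref{Lem:slices} and \ref{Lem:BD}, the nilpotent cones of types $B_n,C_n,D_n$ have points at which they are smoothly equivalent to the vertices of $\widetilde Z_{n+1}$, $Z_n$, $Z_{n-1}$, respectively. In the range of Theorem \ref{Thm:simple} these subscripts are at least $7$. Proposition \ref{Prop:BCD} and Lemma \ref{Lem:transfer}(1) complete the proof. \qed

\end{document}
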